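\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\dist}{\mathrm{dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Sharp moment exponents for the subcritical phase of contact processes
and space-time percolation in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the mean recovery times $\tau_x$ of a contact process on $\Z^d$ are i.i.d.,
rare long-lived sites can keep the infection alive at every infection rate. We
determine how heavy the tail of $\tau_x$ must be for this to happen. For
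nearest-neighbour infection, Klein proved in 1994 that a subcritical phase exists
if $\log(1+\tau_x)$ has a finite moment of order about $4d^2$, while the known
counterexamples have tail exponent at most $d$. We close this gap: any moment of
order larger than $d$ suffices. The result also holds for unoriented space-time
percolation, and so gives a paramagnetic phase for the ground state of the Ising
model in a random transverse field. For infection rates decaying like
$|x-y|^{-\alpha}$, we show that the threshold for the contact process is the moment
of $\tau_x$ of order $d/\alpha$. In both cases a strategy that jumps between rare
regions is matched by a bound on a non-integer moment, as in the quenched large
deviation principle of Birkner, Greven and den Hollander. As a by-product, the
contact process on long-range percolation has a subcritical phase in every
dimension and for every summable connection probability.
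\end{abstract}

\section{Introduction and main results}
\label{S1}

\subsection{Problem setting}
\label{S1.1}

An \emph{environment} on $\Z^d$ consists of mean recovery times
$\tau_x\in(0,\infty)$ and couplings $J_{xy}=J_{yx}\in[0,\infty)$, $x\neq y$. We
assume throughout that the $\tau_x$ are i.i.d., and that the $\tau_x$ and the
couplings of the different pairs $\{x,y\}$ are all independent. Write $\Pr,\E$ for
the law of the environment and its expectation, and $|\cdot|$ for the supremum norm.

Fix an environment and $\lambda>0$. On each line $\{x\}\times\R$ place \emph{cuts}
at rate $1/\tau_x$, and for each ordered pair $(x,y)$ place \emph{arrows} from $x$
to $y$ at rate $\lambda J_{xy}$, according to independent Poisson processes. Write
$P,E$ for this \emph{quenched} law and its expectation. An \emph{open path} is a
path in $\Z^d\times\R$ made of finitely many arrows and cut-free vertical segments,
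each traversed in either direction. We write $A\leftrightarrow B$ if an open path
joins $A$ to $B$. This is \emph{space-time percolation} \cite{BG91}.

An \emph{infection path} is an open path that moves forward in time and respects
the direction of the arrows. In the \emph{contact process} started from the origin,
$x$ is infected at time $t$ if an infection path leads from $(0,0)$ to $(x,t)$. Let
$\Theta$ be the supremum of the times at which some site is infected, and put
\begin{equation}
\lambda_c:=\sup\{\lambda>0\colon\,P(\Theta<\infty)=1\ \ \Pr\text{-a.s.}\},
\qquad \sup\emptyset:=0.
\end{equation}
We ask for which laws of the environment $\lambda_c>0$. There are two main cases.
\begin{itemize}
\item[(SR)] \emph{Short range}: the couplings of nearest neighbours are i.i.d.\
copies of a random variable $J$, and all other couplings vanish.
\item[(LR)] \emph{Long range}: $J_{xy}=|x-y|^{-\alpha}$ for some $\alpha>d$.
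\end{itemize}

In case (SR) the relevant assumption is the \emph{logarithmic moment condition}
\begin{equation}
\label{logmom}
\E\big[\log^\beta(1+\tau_0)\big]+\E\big[\log^\beta(1+J)\big]<\infty .
\end{equation}
Extending work of Campanino, Klein and Perez \cite{CKP91}, Klein \cite{Kl94} proved
that all open clusters are bounded for small $\lambda$, and hence that
$\lambda_c>0$, if (\ref{logmom}) holds with
\begin{equation}
\label{klein}
\beta>2d^2\Big(1+\sqrt{1+\tfrac1d}+\tfrac1{2d}\Big).
\end{equation}
The right-hand side is about $19.8$ for $d=2$ and $41.8$ for $d=3$. In the opposite
direction, for constant couplings and bounded recovery rates, the subcritical phase
disappears if $u^d\,\Pr(\log\tau_0>u)\to\infty$. See Aizenman, Klein and Newman
\cite{AKN93} for percolation in $d\geq2$, and Newman and Volchan \cite{NV96} for the
contact process in $d=1$. For the contact process in $d=1$, a first logarithmic
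moment suffices for extinction at small $\lambda$ (Liggett \cite{Li91}). For
$d\geq2$ we know of no result that narrows the gap between $d$ and (\ref{klein}).

\subsection{Main theorems}
\label{S1.2}

For $R,q\geq1$, let
\begin{equation}
B_{R,q}:=\{x\in\Z^d\colon\,|x|<R\}\times\big(-e^{R^{1/q}},e^{R^{1/q}}\big).
\end{equation}

\begin{theorem}
\label{thmSR}
{\bf [Short range]}
Assume {\rm (SR)}, and {\rm (\ref{logmom})} for some $\beta>d$. For every $m>0$ and
$q\in[1,\beta/d)$ there is a $\lambda_0>0$ such that, for $\lambda\leq\lambda_0$ and
$\Pr$-a.s.,
\begin{equation}
\label{decay}
P\big((0,0)\leftrightarrow B_{R,q}^c\big)\leq e^{-mR}
\qquad\text{for all large enough }R.
\end{equation}
In particular, all open clusters are a.s.\ bounded for $\lambda\leq\lambda_0$, and
$\lambda_c>0$.
\end{theorem}

\begin{theorem}
\label{thmLR}
{\bf [Long range]}
Assume {\rm (LR)}, and $\E[\tau_0^\beta]<\infty$ for some $\beta\in(d/\alpha,1]$. If
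\begin{equation}
\label{LRcond}
\lambda^\beta\,\E[\tau_0^\beta]\sum_{x\neq0}|x|^{-\alpha\beta}\leq 1/e,
\end{equation}
then $\E\big[(E[\Theta])^\beta\big]<\infty$. In particular, $\lambda_c>0$.
\end{theorem}

\noindent
Neither exponent can be lowered.

\begin{theorem}
\label{thmsharp}
{\bf [Sharpness]}
In {\rm (a)} and {\rm (b)} assume {\rm (SR)} with $J=1$ and $\tau_0\geq1$.\\
{\rm (a)} If $\Pr(\log\tau_0>u)\geq u^{-\beta}$ for some $\beta\in(0,d)$ and all
large $u$, then $\lambda_c=0$.\\
{\rm (b)} If $\E[\log^d\tau_0]=\infty$, then {\rm (\ref{decay})} fails $\Pr$-a.s.\
for all $\lambda,m>0$ and $q\geq1$.\\
{\rm (c)} Assume {\rm (LR)}. If $\Pr(\tau_0>u)\geq u^{-\beta}$ for some
$\beta\in(0,d/\alpha)$ and all large $u$, then $\lambda_c=0$.
\end{theorem}

\noindent
Part (a) is of the type proved in \cite{AKN93,NV96}, and we include it for
completeness. The main content of the paper is in Theorems~\ref{thmSR} and
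\ref{thmLR}. The long-range model was studied non-rigorously by Juh\'asz, Kov\'acs
and Igl\'oi \cite{JKI15}, who predict that the critical dynamical exponent equals
$\alpha$. The threshold $d/\alpha$ is the tail exponent at which the longest recovery
time in a box of side $r$ is of order $r^\alpha$, in line with that prediction.

One motivation for \cite{CKP91,AKN93,Kl94} was the Ising model in a random
transverse field. For finite $\Lambda\subset\Z^d$, let $\langle\cdot\rangle_\Lambda$
be the ground state of
\begin{equation}
H_\Lambda:=-\lambda\sum_{\{x,y\}\subset\Lambda}J_{xy}\,\sigma^3_x\sigma^3_y
-\sum_{x\in\Lambda}\tau_x^{-1}\sigma^1_x,
\end{equation}
where $\sigma^1,\sigma^3$ are the Pauli matrices.

\begin{corollary}
\label{corIsing}
Under the assumptions of Theorem~{\rm\ref{thmSR}}, for $\lambda\leq\lambda_0$ and
$\Pr$-a.s., there is a $C<\infty$ such that
$0\leq\langle\sigma^3_0\sigma^3_x\rangle_\Lambda\leq Ce^{-m|x|}$ for all finite
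$\Lambda$ containing $0$ and all $x\in\Lambda$.
\end{corollary}

The proof of Theorem~\ref{thmLR} has two further consequences for the contact
process.

\begin{theorem}
\label{thmmore}
{\rm (a)} Assume {\rm (SR)}. Then $\lambda_c>0$ as soon as
\begin{equation}
\label{martin}
\int_0^\infty\Big[\Pr\big(\log(1+\tau_0)>u\big)^{1/d}
+\Pr\big(\log(1+J)>u\big)^{1/d}\Big]\,du<\infty.
\end{equation}
{\rm (b)} Assume that $\tau_0=1$, that $J_{xy}\in\{0,1\}$, and that
$\Delta:=\sup_x\sum_y\Pr(J_{xy}=1)<\infty$. Then $\lambda_c\geq1/(e\Delta)$.
\end{theorem}

\noindent
Part (a) comes within a logarithmic factor of the tail $u^{-d}$. Part (b) covers
long-range percolation with $\Pr(J_{xy}=1)\asymp|x-y|^{-s}$ for all $d\geq1$ and
$s>d$. For $d=1$, positivity of $\lambda_c$ was proved by Can \cite{Ca15} for
$s>102$, and by Jahnel, L\"uchtrath and M\"onch \cite{JLM25} for $s>2$.

We do not obtain a necessary and sufficient condition at the borderline exponents
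$d$ and $d/\alpha$. In case (LR) our result concerns the contact process only, and
not percolation or the Ising model.

\subsection{Heuristic explanation of main theorems}
\label{S1.3}

Within distance $r$ of the origin there are about $r^d$ sites. In case (LR), if
$\tau_0$ has tail exponent $\kappa$, then the best of them stays infected for a time
$r^{d/\kappa}$. Sending the infection over a distance $r$ takes a time $r^\alpha$. So
the infection can hop to ever better sites when $\kappa<d/\alpha$. In case (SR), if
$\log\tau_0$ has tail exponent $\kappa$, then the two times are $\exp(r^{d/\kappa})$
and $\exp(Cr)$, and hopping works when $\kappa<d$. The task is to show that no
cooperation between many moderately good sites does better.

Birkner, Greven and den Hollander \cite{BGdH10} face the same task for a renewal
process with algebraic tail that searches a random sequence for rare stretches. They
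coarse-grain the sequence and estimate a non-integer moment of the quenched sum over
all searches, at an order just above the one at which the jump weights stop being
summable (\cite{BGdH10}, Lemma~2.1, which in turn follows Toninelli \cite{To08}).
This shows that jumping to rare stretches is asymptotically optimal, in a situation
where the first moment is useless. We take this idea from \cite{BGdH10}.

It does not apply directly. A renewal process collects each reward once, whereas two
long-lived sites can reinfect each other, and the resulting sum over walks diverges.
We need a bound in which each site is counted once.
\begin{enumerate}
\item[(1)] For the contact process we remember who infected whom, and forbid a site
to recover while it has descendants. This gives a reversible Markov chain on trees,
and bounds $E[\Theta]$ by a sum over trees. The moment estimate of \cite{BGdH10}
extends to this sum. When the underlying graph is itself a tree, chains of this kind
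appear in Puha \cite{Pu99} and in Bhamidi, Nam, Nguyen and Sly \cite{BNNS21}. The
point here is that cycles in the graph do no harm.
\item[(2)] Open paths can move backward in time, so for percolation we coarse-grain
instead. Each box receives a weight that controls the cost of severing all vertical
connections through it. Weights add up from one scale to the next, and are erased
once they are small compared with the side of the box. Their moment of order $\beta$
contracts when $\beta>d$. Alternating between spatial and temporal estimates is the
scheme of \cite{CKP91,Kl94}, where the cost of severing a bad region is bounded in
terms of its volume. Replacing the volume by the weight is what yields the exponent
$d$. Related hierarchies of defects are used by G\'acs \cite{Ga01} and by M\'enard
and Singh \cite{MS16}.
\end{enumerate}

\subsection{Outline}

Section~\ref{S2} contains the two lemmas behind (1). Section~\ref{S3} carries out (2)
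and gives an upper bound on connection probabilities. Section~\ref{S4} gives the lower
bound, i.e., Theorem~\ref{thmsharp}. Theorem~\ref{thmSR} and Corollary~\ref{corIsing}
are proved in Section~\ref{S5}, and Theorems~\ref{thmLR} and \ref{thmmore} in
Section~\ref{S6}.

\section{Preparatory facts}
\label{S2}

Let $\mathcal{G}$ be the set of finite trees whose vertices are distinct sites of
$\Z^d$, one of which is the root $0$. Any pair of sites may be an edge. Put
\begin{equation}
\label{Zdef}
w(G):=\prod_{x\text{ vertex of }G}\tau_x\prod_{\{x,y\}\text{ edge of }G}\lambda J_{xy},
\qquad Z:=\sum_{G\in\mathcal{G}}w(G).
\end{equation}
Section~\ref{S2.1} bounds the moments of $Z$, and Section~\ref{S2.2} bounds
$E[\Theta]$ by $Z$.

\subsection{A core lemma}
\label{S2.1}

\begin{lemma}
\label{core}
Let $\beta\in(0,1]$ and $a(x,y):=\E[(\lambda J_{xy}\tau_y)^\beta]$. If
$\sup_x\sum_{y\neq x}a(x,y)\leq1/e$, then $\E[Z^\beta]\leq e\,\E[\tau_0^\beta]$.
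\end{lemma}

\begin{proof}
The map $u\mapsto u^\beta$ is subadditive, and no site or pair occurs twice in
$w(G)$. By independence,
\begin{equation}
\label{fracmom}
\E[Z^\beta]\leq\sum_{G\in\mathcal{G}}\E[w(G)^\beta]
=\E[\tau_0^\beta]\sum_{G\in\mathcal{G}}\ \prod_{y\in G\setminus\{0\}}a(\bar y,y),
\end{equation}
where $\bar y$ is the parent of $y$. Let $F_n(x)$ be the analogue of the last sum for
trees rooted at $x$ of height at most $n$. Then $F_0(x)=1$. Decomposing a tree at its
root, and dropping the requirement that the subtrees be disjoint, we get
\[
F_n(x)\leq\prod_{y\neq x}\big[1+a(x,y)F_{n-1}(y)\big]
\leq\exp\Big[e^{-1}\sup_yF_{n-1}(y)\Big].
\]
By induction $F_n(x)\leq e$ for all $n$ and $x$. Let $n\to\infty$.
\end{proof}

\subsection{Domination by a reversible chain on trees}
\label{S2.2}

\begin{lemma}
\label{treechain}
For every environment, $E[\Theta]\leq Z$.
\end{lemma}

\begin{proof}
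Fix a finite set $\Lambda\ni0$. Let $\Theta_\Lambda$ be defined like $\Theta$, using
only infection paths inside $\Lambda$, and let $Z_\Lambda$ be the part of $Z$ that
comes from trees inside $\Lambda$. Define a process $(G_t)_{t\geq0}$ with values in
$\mathcal{G}\cup\{\emptyset\}$ by $G_0=\{0\}$ and the following two rules.
\begin{itemize}
\item At an arrow from a vertex $x$ of the tree to a site $y\in\Lambda$ that is not in
the tree, attach $y$ as a child of $x$.
\item At a cut at a vertex $y$ of the tree that has no children, remove $y$.
\end{itemize}
All other cuts and arrows are ignored.

Every site infected at time $t$ by a path inside $\Lambda$ is a vertex of $G_t$. This
follows by induction over the successive cuts and arrows. Indeed, after an arrow from
an infected site its target is in the tree, and a site leaves the tree only at a cut,
when it also becomes healthy. Hence $\Theta_\Lambda$ is at most the hitting time of
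$\emptyset$.

Add a transition from $\emptyset$ to $\{0\}$ at rate $1$, and put $w(\emptyset):=1$.
We obtain an irreducible Markov chain on the finite set consisting of $\emptyset$ and
the trees inside $\Lambda$ with positive weight. If $G'$ arises from $G$ by attaching
$y$ to $x$, then $G\to G'$ has rate $\lambda J_{xy}$, $G'\to G$ has rate $1/\tau_y$,
and $w(G')=w(G)\lambda J_{xy}\tau_y$. Also $w(\{0\})=\tau_0$. So $w$ satisfies
detailed balance, and the stationary probability of $\emptyset$ is $1/(1+Z_\Lambda)$.
Each visit to $\emptyset$ has mean length $1$, and so the mean time needed to go from
$\{0\}$ to $\emptyset$ equals $Z_\Lambda$.

Thus $E[\Theta_\Lambda]\leq Z$. Each infection path visits finitely many sites, so
$\Theta_\Lambda\uparrow\Theta$ as $\Lambda\uparrow\Z^d$.
\end{proof}

\section{Upper bound}
\label{S3}

In this section we assume (SR), and (\ref{logmom}) with $\beta>d$. Fix
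$\theta\in(d/\beta,1)$ and put $\varepsilon:=\theta\beta-d>0$. Define
\begin{equation}
\label{scales}
b:=2+3^{d+1},\qquad Q_n:=(4b+1)^n,\qquad L_0:=2,\qquad L_n:=Q_nL_{n-1}\quad(n\geq1).
\end{equation}
Since $\log L_n$ grows like $n^2$, every sequence that grows at most exponentially in
$n$ is bounded by $L_n^{o(1)}$. In particular, $L_{n+1}=L_n^{1+o(1)}$.

An \emph{$n$-box} is a set $L_nz+\{0,\dots,L_n-1\}^d$ with $z\in\Z^d$. For $n\geq1$ it
is the union of $Q_n^d$ $(n-1)$-boxes, its \emph{children}. For an $n$-box $\Lambda$,
let $\Lambda^+$ be the union of the $3^d$ $n$-boxes within distance $1$ of $\Lambda$.
In Step~1 we declare each box \emph{good} or \emph{bad}, depending on the environment.
An $n$-box $\Lambda$ is called \emph{clean} if all $n$-boxes in $\Lambda^+$ are good.

Given time scales $T_n$, an $n$-box $\Lambda$ and $t\in\R$, let $A(\Lambda,t)$ be the
event that some open path starts in $\Lambda\times[t,t+T_n]$ and reaches spatial
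distance $L_n-1$ or temporal distance $T_n$ from its starting point.

\begin{proposition}
\label{propub}
For every large enough $\mu$ there are $\lambda_0>0$ and deterministic
$T_0\leq T_1\leq\cdots$, with integer ratios and with
$\log T_n\leq L_n^{\theta+o(1)}$, such that the following holds. For
$\lambda\leq\lambda_0$, every environment, every $n\geq0$, every clean $n$-box
$\Lambda$ and every $t\in\R$,
\begin{equation}
P(A(\Lambda,t))\leq e^{-\mu L_n/2}.
\end{equation}
\end{proposition}

\noindent
The proof takes up Sections~\ref{S3.1}--\ref{S3.5}. Call an event \emph{decreasing} if
it is preserved by adding cuts and deleting arrows. We use the Harris--FKG inequality
for Poisson processes, which says that decreasing events are positively correlated
(\cite{LP18}, Theorem~20.4).

\subsection{Step 1: Coarse-graining the environment}
\label{S3.1}

With $e_1,\dots,e_d$ the unit vectors, put
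\begin{equation}
\label{Udef}
U_x:=\log(1+\tau_x)+\sum_{i=1}^d\log(1+J_{x,x+e_i}).
\end{equation}
These random variables are i.i.d.\ and have a finite moment of order $\beta$. Let
$\rho_n:=\rho L_n^\theta$, where $\rho\geq1$ is chosen in Lemma~\ref{badprob} below. We
define recursively a \emph{load} $S(\Lambda)$ and a \emph{weight} $W(\Lambda)$.
\begin{itemize}
\item For a $0$-box, $S(\Lambda):=\sum_{x\in\Lambda}U_x$. The box is good if
$S(\Lambda)\leq\rho_0$.
\item For an $n$-box with $n\geq1$, $S(\Lambda)$ is the sum of the weights of its
children. The box is good if $S(\Lambda)\leq\rho_n$ and at most one child is bad.
\item A good box has weight $0$. A bad $n$-box has weight
$W(\Lambda):=S(\Lambda)\vee\rho_n$.
\end{itemize}
The weights of different $n$-boxes are i.i.d. Write $S(\Lambda^+)$ and $W(\Lambda^+)$
for the sums of the loads and of the weights of the $n$-boxes in $\Lambda^+$. Every
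$n$-box $\Lambda'$ satisfies $S(\Lambda')\leq\rho_n\vee W(\Lambda')$. If $\Lambda$ is
not clean, then $W(\Lambda^+)\geq\rho_n\geq1$. Therefore
\begin{equation}
\label{load}
S(\Lambda^+)\leq
\begin{cases}
3^d\rho_n&\text{if $\Lambda$ is clean},\\
3^dW(\Lambda^+)&\text{otherwise}.
\end{cases}
\end{equation}

\begin{lemma}
\label{badprob}
If $\rho$ is large enough, then for all $n\geq0$ a given $n$-box is bad with
probability at most $2^nL_n^{-\varepsilon}$.
\end{lemma}

\begin{proof}
Let $M_n:=\E[(W(\Lambda)/\rho_n)^\beta]$ for an $n$-box $\Lambda$. The probability that
$\Lambda$ is bad is at most $M_n$.

Let $n\geq1$, and let $W_i$ be the weights of the children. If none of them is bad,
then $W(\Lambda)=0$. If exactly one is bad, then $W(\Lambda)\leq\max_iW_i$. This case
contributes at most
$Q_n^d(\rho_{n-1}/\rho_n)^\beta M_{n-1}=Q_n^{-\varepsilon}M_{n-1}$ to $M_n$. If at
least two are bad, then $\max_iW_i\geq\rho_{n-1}$, and so
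\[
\Big(\frac{W(\Lambda)}{\rho_n}\Big)^\beta
\leq Q_n^{d\beta}\max_i\Big(\frac{W_i}{\rho_{n-1}}\Big)^\beta
\leq Q_n^{d\beta}\sum_{i\neq j}\Big(\frac{W_i}{\rho_{n-1}}\Big)^\beta 1_{\{W_j>0\}}.
\]
By independence, it follows that
\begin{equation}
\label{recursion}
M_n\leq M_{n-1}\big(Q_n^{-\varepsilon}+Q_n^{d(\beta+2)}M_{n-1}\big).
\end{equation}
By the remark below (\ref{scales}), there is a $c\in(0,1]$ such that
$c\,2^{n-1}L_{n-1}^{-\varepsilon}Q_n^{d(\beta+2)}\leq Q_n^{-\varepsilon}$ for all
$n\geq1$. Since $M_0\to0$ as $\rho\to\infty$, we can arrange that
$M_0\leq cL_0^{-\varepsilon}$. Then (\ref{recursion}) gives, by induction,
$M_n\leq2Q_n^{-\varepsilon}M_{n-1}\leq c\,2^nL_n^{-\varepsilon}$.
\end{proof}

From now on $\rho$ is fixed. The rest of Section~\ref{S3} holds for every environment.

\subsection{Step 2: Setting up the induction}
\label{S3.2}

Let $\Gamma:=2\cdot9^d$. For $\mu\geq1$, $T_0\geq1$ and $n\geq1$, define
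\begin{equation}
\label{times}
\kappa_n:=\Gamma^{n+1}\rho_n,\qquad K_n:=\lceil\mu L_ne^{\kappa_n}\rceil,\qquad
T_n:=6K_nT_{n-1},\qquad\ell_n:=\log\big(18K_n(3Q_n)^d\big),
\end{equation}
and
\begin{equation}
\label{mass}
\mu_0:=\mu,\qquad\mu_n:=\mu_{n-1}-\frac{b\mu}{Q_n}-\frac{2\ell_n}{L_{n-1}}.
\end{equation}
We have $\kappa_n=L_{n-1}^{\theta+o(1)}$, which gives $\log T_n\leq L_n^{\theta+o(1)}$.
Because $\theta<1$, it also gives $\sum_{n\geq1}\ell_n/L_{n-1}\leq C(1+\log\mu)$ with
$C$ independent of $\mu$. Moreover $\sum_{n\geq1}b/Q_n=1/4$. Hence, for all large
enough $\mu$,
\begin{equation}
\label{mularge}
\mu/2\leq\mu_n\leq\mu,\qquad 2e^{-\mu L_n/2}\leq Q_{n+1}^{-d}\qquad\text{for all }n\geq0.
\end{equation}
Fix such a $\mu$.

For $D\subset\Z^d$ and a compact interval $I$, a \emph{vertical crossing} of
$D\times I$ is an open path inside $D\times I$ that joins its bottom to its top. Let
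$N(D,I)$ be the decreasing event that there is no such crossing. We will prove the
following two statements for all $n\geq0$ and $t\in\R$.
\begin{itemize}
\item[(A$_n$)] For every clean $n$-box $\Lambda$,
$P(A(\Lambda,t))\leq e^{-\mu_nL_n}$.
\item[(B$_n$)] For every finite union $D$ of $n$-boxes,
\[
-\log P\big(N(D,[t,t+3T_n])\big)
\leq\sum_{n\text{-boxes }\Lambda\subset D}\big[Q_{n+1}^{-d}+\Gamma^{n+1}W(\Lambda^+)\big].
\]
\end{itemize}
The order of the induction is (A$_0$), (B$_0$), (A$_1$), (B$_1$), and so on.

To prove (A$_0$), let $\Lambda$ be a clean $0$-box. Then $\tau_x\leq e^{\rho_0}$ and
$J_{xy}\leq e^{\rho_0}$ for all $x\in\Lambda$ and all $y$. Split $[t-T_0,t+2T_0]$ into
six intervals of length $T_0/2$. On $A(\Lambda,t)$, some $x\in\Lambda$ either touches
an arrow during $[t-T_0,t+2T_0]$ or has no cut in one of the six intervals. Hence
\[
P(A(\Lambda,t))\leq2^d\Big[12d\lambda e^{\rho_0}T_0
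+6\exp\big(-\tfrac12T_0e^{-\rho_0}\big)\Big].
\]
We choose first $T_0$ large and then $\lambda_0\leq\frac12$ small, so that the
right-hand side is at most $e^{-\mu L_0}$ for $\lambda\leq\lambda_0$.

\subsection{Step 3: Cost of severing a region}
\label{S3.3}

\begin{lemma}
\label{sever}
{\rm (A$_0$)} implies {\rm (B$_0$)}. For $n\geq1$, {\rm (A$_n$)} and
{\rm (B$_{n-1}$)} imply {\rm (B$_n$)}.
\end{lemma}

\begin{proof}
Let $D'$ be the union of the $n$-boxes in $D$ that are not clean, and put
$t':=t+T_n$. A vertical crossing of $D\times[t,t+3T_n]$ contains a vertical crossing
of $D\times[t',t'+T_n]$. If the latter visits a clean box $\Lambda$, then
$A(\Lambda,t')$ occurs, because the original path leads from there to time $t$. Hence
\begin{equation}
\label{inclusion}
N(D,[t,t+3T_n])\supset N(D',[t',t'+T_n])\cap
\bigcap_{\Lambda\subset D\text{ clean}}A(\Lambda,t')^c.
\end{equation}
All events on the right are decreasing. By (A$_n$) and (\ref{mularge}),
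$-\log P(A(\Lambda,t')^c)\leq Q_{n+1}^{-d}$ for clean $\Lambda$. By the Harris--FKG
inequality it therefore suffices to show that
\begin{equation}
\label{goal}
-\log P\big(N(D',[t',t'+T_n])\big)\leq\Gamma^{n+1}\sum_{\Lambda\subset D'}W(\Lambda^+).
\end{equation}

Let $n=0$. For $x\in D'$, put $h_x:=(1+\sum_yJ_{xy})^{-1}\leq1\leq T_0$. Consider the
decreasing event that $x$ has a cut in $(t',t'+h_x)$ and touches no arrow during
$[t',t'+h_x]$. Since $2\lambda\leq1$, its probability is at least
\[
e^{-1}\big(1-e^{-h_x/\tau_x}\big)\geq\frac{e^{-1}h_x}{1+\tau_x}.
\]
If this event occurs for all $x\in D'$, then a path that starts at time $t'$ and stays
in $D'\times[t',t'+T_0]$ is trapped below a cut. Each edge has two endpoints. So, by
the Harris--FKG inequality, a box $\Lambda\subset D'$ contributes to the left-hand
side of (\ref{goal}) at most
\[
\sum_{x\in\Lambda}\Big[1+\log(1+\tau_x)+\sum_y\log(1+J_{xy})\Big]
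\leq2^d+2S(\Lambda^+)\leq\Gamma\,W(\Lambda^+),
\]
where the last step uses (\ref{load}) and $W(\Lambda^+)\geq1$.

Let $n\geq1$. Since $T_n\geq3T_{n-1}$, we have
$N(D',[t',t'+T_n])\supset N(D',[t',t'+3T_{n-1}])$. Apply (B$_{n-1}$) to $D'$. Each
$(n-1)$-box lies in $(\Lambda')^+$ for $3^d$ different $(n-1)$-boxes $\Lambda'$. Hence
the children $\Lambda'$ of a box $\Lambda\subset D'$ contribute
\[
\sum_{\Lambda'}\big[Q_n^{-d}+\Gamma^nW((\Lambda')^+)\big]
\leq1+\Gamma^n3^dS(\Lambda^+)\leq1+\Gamma^n9^dW(\Lambda^+)\leq\Gamma^{n+1}W(\Lambda^+).
\]
This proves (\ref{goal}).
\end{proof}

\subsection{Step 4: Cost of crossing clean shells}
\label{S3.4}

Given an $n$-box $\Lambda_0$ and $j\geq1$, the $j$-th \emph{shell} around $\Lambda_0$ is
\[
\{x\in\Z^d\colon\,(j-1)L_n<\dist(x,\Lambda_0)\leq jL_n\}.
\]
It is a union of at most $(2j+1)^d$ $n$-boxes. Call it clean if all of these are clean.

\begin{lemma}
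\label{shells}
Assume {\rm (A$_n$)}. Let $I$ be a compact interval of length $kT_n$, with $k$ an
integer. Suppose that at least $r$ of the first $j$ shells around the $n$-box
$\Lambda_0$ are clean. Then the probability that an open path inside $\Z^d\times I$
leads from $\Lambda_0$ to a site at distance larger than $jL_n$ from $\Lambda_0$ is at
most
\begin{equation}
\big[(2j+1)^d\,k\,e^{-\mu_nL_n}\big]^r.
\end{equation}
\end{lemma}

\begin{proof}
Each arrow changes the distance to $\Lambda_0$ by at most $1$. Hence, for each of the
first $j$ shells, the path has a piece that stays inside the shell and whose endpoints
are at spatial distance at least $L_n-1$. The existence of such a piece depends only
on the cuts in the shell and the arrows with both ends in the shell. So these events
are independent for different shells. Each implies $A(\Lambda,t)$ for one of the boxes
$\Lambda$ of the shell and one of $k$ values of $t$. Apply (A$_n$) and a union bound in
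$r$ clean shells.
\end{proof}

\subsection{Step 5: Passing to the next scale}
\label{S3.5}

\begin{lemma}
\label{next}
For $n\geq1$, {\rm (A$_{n-1}$)} and {\rm (B$_{n-1}$)} imply {\rm (A$_n$)}.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a clean $n$-box. Consider a path that realises $A(\Lambda,t)$, stopped
as soon as it does so. It stays in the time window $I:=[t-T_n,t+2T_n]$, which has
length $18K_nT_{n-1}$. Let $\Lambda_0$ be the child of $\Lambda$ in which it starts, and
let $D$ be the union of $\Lambda_0$ and the first $Q_n-2$ shells around it. Every
$(n-1)$-box $\Lambda'\subset D$ satisfies $(\Lambda')^+\subset\Lambda^+$. All sites of
$D$ are at distance less than $L_n-1$ from the starting point. So the path either
leaves $D$, or stays in $D$ and covers a time interval of length $T_n$.

\medskip\noindent
{\bf 1.} Suppose that it leaves $D$. Since $\Lambda$ is clean, $\Lambda^+$ contains at
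most $3^d$ bad $(n-1)$-boxes. Each of them prevents at most three shells from being
clean. Hence at least $Q_n-2-3^{d+1}=Q_n-b$ of the shells in $D$ are clean. By
Lemma~\ref{shells} at scale $n-1$, the probability of this case is at most
\begin{equation}
\exp\big[-(Q_n-b)(\mu_{n-1}L_{n-1}-\ell_n)\big]
\leq\exp\big[-\mu_{n-1}L_n+b\mu L_{n-1}+Q_n\ell_n\big]=:p.
\end{equation}

\medskip\noindent
{\bf 2.} Suppose that it stays in $D$. The set $D$ consists of at most $(3Q_n)^d$
$(n-1)$-boxes. By (B$_{n-1}$) and (\ref{load}), for every $s\in\R$,
\[
-\log P\big(N(D,[s,s+3T_{n-1}])\big)\leq3^d+\Gamma^n3^dS(\Lambda^+)
\leq3^d+\Gamma^n9^d\rho_n\leq\kappa_n.
\]
Split $I$ into six intervals of length $T_n/2$, and each of these into $K_n$ intervals
of length $3T_{n-1}$. The path spans one of the six, and so contains a vertical
crossing for each of its $K_n$ subintervals. These crossings are independent events.
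Hence the probability of this case is at most
\begin{equation}
6(1-e^{-\kappa_n})^{K_n}\leq6e^{-\mu L_n}\leq6p.
\end{equation}

\medskip\noindent
{\bf 3.} Sum over the $Q_n^d$ choices of $\Lambda_0$. Since
$7Q_n^d\leq e^{Q_n\ell_n}$, we obtain
\[
P(A(\Lambda,t))\leq7Q_n^d\,p
\leq\exp\big[-\mu_{n-1}L_n+b\mu L_{n-1}+2Q_n\ell_n\big].
\]
By (\ref{mass}), the right-hand side equals $e^{-\mu_nL_n}$.
\end{proof}

Lemmas~\ref{sever} and \ref{next} complete the induction. Together with
(\ref{mularge}), this proves Proposition~\ref{propub}.

\section{Lower bound}
\label{S4}

We now make the hopping strategy of Section~\ref{S1.3} precise. Fix $\lambda>0$ and put
$c:=(1-e^{-\lambda})e^{-2}$.

\begin{lemma}
\label{relay}
Let $x\neq y$ and $s>0$, and suppose that $x$ is infected at a stopping time $t_0$.
Given the past, the probability that $x$ has a cut in $[t_0,t_0+s]$, or that $y$ is not
infected at any time in this interval, is at most
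\begin{equation}
\label{fail}
\frac{s}{\tau_x}+
\begin{cases}
\exp\big(-\lambda s|x-y|^{-\alpha}\big)&\text{under {\rm (LR)}},\\
\exp\big(-c^k\lfloor s/k\rfloor\big)
&\text{under {\rm (SR)} with $J=1$ and $\tau_0\geq1$},
\end{cases}
\end{equation}
where $k$ is the $\ell^1$-distance between $x$ and $y$. In the second case, $y$ is
infected at time $t_0+k$ with conditional probability at least $c^k$.
\end{lemma}

\begin{proof}
The first term bounds the probability of a cut at $x$. Under (LR), the second term is
the probability that there is no arrow from $x$ to $y$. Under (SR), fix a shortest
lattice path from $x$ to $y$. Call a time window of length $k$ successful if, for each
$i\leq k$, its $i$-th unit interval contains an arrow along the $i$-th edge of the path
and no cut at either end of that edge. This has probability at least $c^k$,
independently for disjoint windows. If $x$ is infected at the start of a successful
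window, then $y$ is infected at its end.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thmsharp}}]
(a,c) In case (a), pick $\gamma\in(1,d/\beta)$, call $x$ \emph{$n$-rare} if
$\log\tau_x>2^{\gamma n}$, and put $s_n:=\exp(2^{\gamma n-1})$. In case (c), pick
$\gamma\in(\alpha,d/\beta)$, call $x$ $n$-rare if $\tau_x>2^{\gamma n}$, and put
$s_n:=2^{(\alpha+\gamma)n/2}$. In both cases, for large $n$, the probability that
$\{2^n\leq|x|<2^{n+1}\}$ contains no $n$-rare site is at most
$\exp(-2^{(d-\beta\gamma)n})$. By the Borel--Cantelli lemma, $\Pr$-a.s.\ this set
contains an $n$-rare site $x_n$ for all large $n$.

Let $\delta_n$ be the bound (\ref{fail}) with $x=x_n$, $y=x_{n+1}$ and $s=s_n$. Since
$|x_n-x_{n+1}|\leq2^{n+3}$, the choice of $\gamma$ gives $\sum_n\delta_n<\infty$.
Choose $n_1$ with $\sum_{n\geq n_1}\delta_n<1$. With positive probability $x_{n_1}$ gets
infected. Given this, apply Lemma~\ref{relay} successively for $n\geq n_1$. With
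conditional probability at least $1-\sum_{n\geq n_1}\delta_n$, every $x_n$ with
$n\geq n_1$ gets infected and stays infected for a time $s_n$. As $s_n\to\infty$, this
implies $\Theta=\infty$. Since $\lambda$ was arbitrary, $\lambda_c=0$.

\medskip\noindent
(b) Let $M$ be an integer with $mM>2\log(1/c)$, and put $K:=4(M+1)\log(1/c)$. Write
$|z|_1$ for the $\ell^1$-norm. Since $\E[\log^d\tau_0]=\infty$, the second
Borel--Cantelli lemma gives, $\Pr$-a.s., infinitely many $z$ with
$\log\tau_z>K|z|_1$. For such a $z$, put $R:=M|z|_1$ and $y:=Re_1$. The site $z$ gets
infected with probability at least $c^{|z|_1}$. Apply Lemma~\ref{relay} to $z$ and $y$
with $s=\exp(K|z|_1/2)$. Since $k\leq(M+1)|z|_1$, the bound (\ref{fail}) tends to $0$
as $|z|_1\to\infty$. Hence, for arbitrarily large $R$,
\[
P\big((0,0)\leftrightarrow B_{R,q}^c\big)\geq\tfrac12c^{|z|_1}>e^{-mR}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thmSR} and Corollary~\ref{corIsing}}
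\label{S5}

\begin{proof}[Proof of Theorem~{\rm\ref{thmSR}}]
Use the construction of Section~\ref{S3} with $\theta\in(d/\beta,1/q)$ and with
$\mu\geq13m$ large enough. Let $\lambda\leq\lambda_0$.

\medskip\noindent
{\bf 1.} The number of $n$-boxes within distance $4L_{n+1}$ of the origin is
$L_n^{o(1)}$. By Lemma~\ref{badprob} and the Borel--Cantelli lemma, $\Pr$-a.s.\ all of
them are good when $n$ is large. Let $\Lambda_n$ be the $n$-box that contains $0$. For
large $n$, it follows that $\Lambda_{n+1}$ is clean and that the first $2Q_{n+1}$
shells around $\Lambda_n$ are clean.

\medskip\noindent
{\bf 2.} Let $R$ be large, and choose $n$ with $2L_n\leq R<2L_{n+1}$. Then
$\log T_{n+1}\leq L_n^{\theta+o(1)}\leq R^{1/q}$. So an open path from $(0,0)$ to
$B_{R,q}^c$ either reaches one of the times $\pm T_{n+1}$, or reaches a site $x$ with
$|x|\geq R$ within the window $[-T_{n+1},T_{n+1}]$.

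In the first case $A(\Lambda_{n+1},0)$ occurs. By Proposition~\ref{propub}, this has
probability at most $e^{-\mu L_{n+1}/2}\leq e^{-\mu R/4}$.

In the second case $\dist(x,\Lambda_n)>jL_n$, where $j:=\lfloor R/L_n\rfloor-1$
satisfies $R/(3L_n)\leq j\leq2Q_{n+1}$. By Lemma~\ref{shells}, this has probability at
most
\[
\big[(5Q_{n+1})^d\,12K_{n+1}\,e^{-\mu L_n/2}\big]^j\leq e^{-\mu L_nj/4}\leq e^{-\mu R/12}.
\]
Here we use that $\log K_{n+1}\leq L_n^{\theta+o(1)}$ and that $n$ is large. Adding the
two bounds gives (\ref{decay}).

\medskip\noindent
{\bf 3.} By (\ref{decay}), the open cluster of $(0,0)$ is a.s.\ bounded. By translation
invariance the same holds for every point with a rational time coordinate, and hence
for all clusters. Infection paths are open, so $\lambda_c\geq\lambda_0$.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{corIsing}}]
We use the following known fact (\cite{AKN93}; see also \cite{Gr18}, Chapter~9). The
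correlation $\langle\sigma^3_0\sigma^3_x\rangle_\Lambda$ is the probability that
$(0,0)$ is connected to $(x,0)$ in the continuum random-cluster model on
$\Lambda\times\R$ with cluster weight $2$, cut rates $1/\tau_y$ and bridge rates
$2\lambda J_{yz}$. This model is stochastically dominated by space-time percolation
with the same rates. Our arrows, with their directions ignored, are bridges of rate
$2\lambda J_{yz}$. Hence
\[
0\leq\langle\sigma^3_0\sigma^3_x\rangle_\Lambda\leq P\big((0,0)\leftrightarrow(x,0)\big).
\]
Apply (\ref{decay}) with $R=|x|$.
\end{proof}

\section{Proof of Theorems~\ref{thmLR} and \ref{thmmore}}
\label{S6}

\begin{proof}[Proof of Theorem~{\rm\ref{thmLR}}]
Condition (\ref{LRcond}) is the hypothesis of Lemma~\ref{core}. By
Lemmas~\ref{core} and \ref{treechain},
\[
\E\big[(E[\Theta])^\beta\big]\leq\E[Z^\beta]\leq e\,\E[\tau_0^\beta]<\infty.
\]
Because $\alpha\beta>d$, the sum in (\ref{LRcond}) is finite, and so (\ref{LRcond})
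holds for small $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thmmore}}]
(a) We use the theorem of Martin \cite{Ma02} on greedy lattice animals. It says that if
$(U_x)_{x\in\Z^d}$ are i.i.d.\ and non-negative with
$\int_0^\infty\Pr(U_0>u)^{1/d}du<\infty$, then
\[
\frac1n\max\Big\{\sum_{x\in D}U_x\colon\,0\in D,\ D\text{ connected},\ |D|=n\Big\}
\]
converges a.s.\ to a finite constant $u_*$. (For $d=1$ this follows from the law of
large numbers.) By (\ref{martin}), it applies to the variables in (\ref{Udef}). A tree
$G$ with $n$ vertices and positive weight has only nearest-neighbour edges, and so
\[
w(G)\leq\lambda^{n-1}\exp\Big[\sum_{x\in G}U_x\Big]\leq\lambda^{n-1}e^{n(u_*+o(1))},
\]
uniformly in $G$. Lemma~\ref{core}, applied with $\tau_0=J=\beta=1$ and
$\lambda=1/(2de)$, shows that there are at most $e(2de)^{n-1}$ nearest-neighbour trees
in $\mathcal{G}$ with $n$ vertices. Hence $Z<\infty$ $\Pr$-a.s.\ when
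$\lambda<e^{-u_*}/(2de)$, and Lemma~\ref{treechain} gives the claim.

\medskip\noindent
(b) For $\lambda\leq1/(e\Delta)$, Lemma~\ref{core} with $\beta=1$ gives $\E[Z]\leq e$.
By Lemma~\ref{treechain}, $E[\Theta]<\infty$ $\Pr$-a.s.
\end{proof}

\end{document}
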